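\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\cs}{\mathsf c}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Pev}{\mathcal P_{\mathrm{ev}}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bn}{\bar\nabla}
\newcommand{\bN}{\overline N}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\title{Sharp Gevrey regularity for steady potential flow\\ at the critical Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a plane analytic profile of positive curvature, we prove that the steady potential flow at the critical Mach number is of Gevrey class $3/2$ up to the wall, sonic points included. The estimates are uniform along the subsonic branch. The exponent is optimal: for a generic symmetric analytic profile, the critical flow lies in no Gevrey class of lower order. For these profiles the surface velocity is infinitely differentiable in the Mach number up to the critical value, but has no analytic continuation through it. In particular, its Janzen--Rayleigh series diverges at every supercritical Mach number.
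\end{abstract}

\noindent\textbf{Key words.} Potential flow, critical Mach number, Gevrey regularity, Janzen--Rayleigh expansion, transonic controversy.

\noindent\textbf{AMS subject classifications.} 76G25, 76H05, 35J70, 35B65, 35H20.

\section*{Introduction}

A gas streaming past a body accelerates along its sides, and reaches the speed of sound there while the incoming stream is still subsonic. The Mach number of the stream at which this first happens is called critical. Below it, the equations are uniformly elliptic and the flow past an analytic body is analytic, both in space and in the Mach number. Whether this analyticity survives at the threshold decides whether subsonic flows can be continued analytically into shock-free transonic ones.

In the exterior $\Omega\subset\mathbb R^2$ of a convex body with boundary $\Gamma$ and unit normal $\nu$, we consider the steady irrotational flow, without circulation, of a polytropic gas:
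\begin{equation}\label{eq:flow}
\dv(\rho u)=0,\quad u=\nabla\phi\ \text{ in }\Omega,\qquad
u\cdot\nu=0\ \text{ on }\Gamma,\qquad
u\to\sigma e_1\ \text{ at infinity}.
\end{equation}
The sound speed and the density are given by $\cs^2=\frac{\gamma+1}2-\frac{\gamma-1}2|u|^2$ and $\rho=\cs^{2/(\gamma-1)}$, with $\gamma>1$. In these units a point is sonic when $|u|=1$.

Existence and uniqueness below the critical speed are classical \cite{Shiffman,Bers54,FG}. At the critical speed, Chen, Dafermos, Slemrod and Wang \cite{CDSW} obtained a bounded weak solution as an almost everywhere limit of subsonic flows; see \cite{XX} for nozzles and \cite{HWW} for higher dimensions. Sonic sets of smooth flows are studied in \cite{GS,WX16}. The closest regularity result known to us is due to Wang and Xin \cite{WX21}, who construct Lipschitz subsonic-sonic flows in general plane nozzles and locate their sonic points.

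The behavior just above the threshold is the subject of the \emph{transonic controversy}; see \cite{Bers58}. Morawetz \cite{Morawetz} showed that a smooth transonic flow does not survive suitable local changes of the profile. This does not decide what happens when an analytic profile is kept fixed and the Mach number is raised. That question has been studied through the Janzen--Rayleigh series \cite{Janzen,Rayleigh}, the expansion of $u/\sigma$ in powers of the squared Mach number of the stream. Van Dyke and Guttmann \cite{VDG} inferred from a long computed series for the circle that convergence persists slightly beyond the critical Mach number. The numerical evidence was examined again in \cite{GT,VD}, and recent computations are in \cite{WK}. A formal local expansion at the sonic point of a related model appears in \cite{JPR}, where its convergence is left open.

We determine the optimal regularity at the threshold and answer the continuation question for generic symmetric profiles. Section \ref{sec:wall} shows that the linearized operator controls $2/3$ of a tangential derivative, uniformly in the Mach number. In Section \ref{sec:gevrey} we deduce Gevrey estimates by induction on the order of differentiation. As in the analytic regularity proofs of \cite{DFSS,MS}, an interpolation inequality leaves a spare power of the growth constant, which closes the induction. Section \ref{sec:sharp} proves optimality. After conjugation by an exponential weight in frequency, the linearized problem at a sonic point reduces to an Airy eigenvalue problem, and an eigenfunction obstructs any better regularity. This mechanism is related to M\'etivier's example of a hypoelliptic operator that is not analytic hypoelliptic \cite{Metivier}.

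\subsection*{Main results}

Fix $R>0$. Let $X$ be the Banach space of real functions on $\T=\mathbb R/2\pi\mathbb Z$ with $\|h\|_X=\sum_k|\hat h(k)|e^{R|k|}<\infty$, and let
\[
\cP=\{h\in X:\ r:=h+h''>0\},\qquad \Pev=\{h\in\cP:\ h\text{ is even}\}.
\]
Each $h\in\cP$ is the support function of a body with analytic boundary and curvature $1/r$. Every analytic profile of positive curvature arises in this way for some $R$. Even functions correspond to bodies that are symmetric about the axis of the stream. A constant is \emph{uniform} if it depends only on $\gamma$, $R$, and upper bounds for $\|h\|_X$ and $1/r$.

By a \emph{flow} we mean a solution of \eqref{eq:flow} with $|u|\le1$ and $u-\sigma e_1\in H^\infty(\Omega)=\bigcap_kH^k(\Omega)$. It is \emph{subsonic} if $\sup|u|<1$. We write $u\in G^s(\overline\Omega)$ if $\sup_\Omega|\partial^\alpha u|\le C^{|\alpha|+1}|\alpha|!^{\,s}$ for some $C$ and all $\alpha$.

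\begin{theorem}\label{th:A}
For each $h\in\cP$ there is $\sigma_c\in(0,1)$ such that \eqref{eq:flow} has a unique flow $u_\sigma$ for $0\le\sigma\le\sigma_c$, which is subsonic for $\sigma<\sigma_c$. The critical flow $u_{\sigma_c}$ has sonic points, all of them on $\Gamma$. With a uniform constant $C$,
\begin{equation}\label{eq:gevrey}
\sup_\Omega|\partial^\alpha u_\sigma|\le C^{|\alpha|+1}|\alpha|!^{\,3/2}
\qquad\text{for all }\alpha\in\mathbb N_0^2,\quad 0\le\sigma\le\sigma_c .
\end{equation}
For every $k$, the map $\sigma\mapsto u_\sigma-\sigma e_1\in H^k(\Omega)$ is analytic on $[0,\sigma_c)$ and of class $C^\infty$ on $[0,\sigma_c]$.
\end{theorem}

\begin{theorem}\label{th:B}
For all $h$ in a dense $G_\delta$ subset of $\Pev$, the following hold.
\begin{enumerate}
\item[(a)] The critical flow does not belong to $G^s(\overline\Omega)$ for any $s<3/2$.
\item[(b)] Its restriction to $\Gamma$ is not real analytic.
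\item[(c)] The map $\sigma\mapsto u_\sigma|_\Gamma\in L^1(\Gamma)$ has no holomorphic continuation to a neighborhood of $\sigma_c$. The Janzen--Rayleigh series diverges in $L^1(\Gamma)$ at every Mach number above the critical one.
\end{enumerate}
\end{theorem}

\subsection*{Consequences and scope}

Theorem \ref{th:A} applies to the circle and to all ellipses. It identifies the weak sonic limit of \cite{CDSW} as a classical solution, which is approached at the rate $O(\sigma_c-\sigma)$ in every $C^k$ norm. It also rules out poles and algebraic or logarithmic branch points of the Janzen--Rayleigh series at the critical Mach number. The singularity in Theorem \ref{th:B}(c) is therefore invisible to every finite number of derivatives.

Theorem \ref{th:B} holds for profiles arbitrarily close to the circle in an analytic norm, but it does not decide the case of the circle itself. Part (c) concerns the whole surface velocity, and not the scalar series at one prescribed point.

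\section{The potential flow equation near the wall}\label{sec:wall}

In this section $u$ is any subsonic flow. Constants $c,C>0$ are uniform, and $\simeq$ denotes comparability with such constants. In particular, no constant depends on $1-\sup|u|$.

\subsection{Notation and setting}

Let $\xi^\perp=(-\xi_2,\xi_1)$, $\nu=(\cos\theta,\sin\theta)$ and $\tau=\nu^\perp$. We use the global coordinates
\begin{equation}\label{eq:coord}
x=(h(\theta)+y)\nu+h'(\theta)\tau,\qquad (\theta,y)\in\T\times[0,\infty).
\end{equation}
Here $y$ is the distance to the body, and $\partial_\theta x=J\tau$ with $J=r+y$. We write
\[
\partial=\partial_\theta,\qquad D=-i\partial,\qquad \jD=(1+D^2)^{1/2},\qquad \bn=(\partial_\theta,\partial_y),\qquad \cC=\T\times(0,1).
\]
Until Section \ref{sec:weights}, $\|\cdot\|$ and $\|\cdot\|_\infty$ are the norms of $L^2(\cC)$ and $L^\infty(\cC)$.

Set $q=|u|$, $w=1-q^2$ and $M=q/\cs$, so that $1-M^2\simeq w$. The derivative of the mass flux $m(u)=\rho u$ is
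\[
a=\rho\,(I-\cs^{-2}u\otimes u),
\]
with eigenvalues $\rho$ and $\rho(1-M^2)$. Thus $m$ is strictly monotone on the closed unit disc. The stream function is defined by $\nabla\psi=\rho u^\perp$ and $\psi|_\Gamma=0$. Let $\mathcal L=\Delta-\cs^{-2}\sum u_iu_j\partial_{x_i}\partial_{x_j}$, so that $\mathcal L\phi=0$. Differentiating the equation and the boundary condition gives
\begin{gather}
-\dv(a\nabla w)=2\sum_ka\nabla u_k\cdot\nabla u_k,\qquad \partial_yw=2q^2/r\ \text{ on }\Gamma,\label{eq:wdiv}\\
-\mathcal Lw=2|\nabla u|^2+\frac{|\nabla w|^2}{2\cs^2}+\frac{(\gamma-1)(u\cdot\nabla w)^2}{2\cs^4}\ge0 .\label{eq:wnondiv}
\end{gather}
With $p=\bn\phi$, the problem reads
\begin{equation}\label{eq:F}
\partial F_1+\partial_yF_2=0,\qquad F_2|_{y=0}=0,\qquad F(\theta,y,p)=(\rho p_1/J,\ \rho Jp_2).
\end{equation}
The matrix $A=\partial F/\partial p$ is symmetric, with $A_{11}=a\tau\cdot\tau/J$, $A_{12}=a\tau\cdot\nu$ and $A_{22}=Ja\nu\cdot\nu$.

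Where $w$ is bounded below, the equation is uniformly elliptic. There we use the classical interior and boundary estimates: H\"older estimates for the gradient and Schauder estimates \cite{LU}, and analytic estimates \cite[Chapter 6]{Morrey}.

\subsection{A uniform Lipschitz estimate}

We write $\Omega_d(x)=\{x'\in\Omega:|x'-x|<d\}$.

\begin{lemma}\label{lem:away}
For each $\delta>0$ there are uniform constants $d_\delta,C_\delta>0$ such that $w(x)\ge\delta$ implies $w\ge\delta/2$ in $\Omega_{d_\delta}(x)$ and $|\nabla u(x)|\le C_\delta$.
\end{lemma}

\begin{proof}
Testing \eqref{eq:wdiv} with $\eta^2$ and using $\nabla w=-2\sum u_k\nabla u_k$, we obtain
\[
\int_\Omega\eta^2w|\nabla u|^2\le C\int_\Omega|\nabla\eta|^2+C\int_\Gamma\eta^2 .
\]
A logarithmic cutoff between the radii $d$ and $\sqrt d$ gives, for small $d$,
\begin{equation}\label{eq:smallenergy}
\int_{\Omega_d(x)}|\nabla w^{3/2}|^2\le C/|\log d| .
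\end{equation}

Suppose that the first assertion fails. Then there are flows, points $x_j$ and radii $d_j\to0$ with $w(x_j)\ge\delta$ and $\inf_{\Omega_{d_j}(x_j)}w=\delta/2$. The rescaled H\"older estimate for $u$ in $\Omega_{d_j}(x_j)$ shows that $w\ge7\delta/8$ on a fixed fraction of this set. By \eqref{eq:smallenergy} and Poincar\'e's inequality, $w^{3/2}$ differs from a constant by $o(1)$ in the rescaled $H^1$ norm on $\Omega_{3d_j}(x_j)$. Fubini's theorem and the one-dimensional Sobolev inequality then provide, for large $j$, a radius $d_j'\in(2d_j,3d_j)$ such that $w\ge3\delta/4$ on $\Omega\cap\{|x-x_j|=d_j'\}$.

Fix $C_1>2\max(1/r)$. Since $y$ is a convex function of $x$, \eqref{eq:wnondiv} gives $\mathcal L(w-C_1y)\le0$. Moreover $\partial_y(w-C_1y)<0$ on $\Gamma$. The minimum of $w-C_1y$ over the closure of $\Omega_{d'_j}(x_j)$ is therefore attained on the circular arc. Hence $w\ge3\delta/4-Cd_j$ in this set, a contradiction. The bound on $\nabla u(x)$ now follows from uniform ellipticity.
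\end{proof}

Near the sonic state we work in the potential-stream coordinates, as in \cite{WX21}, and apply Bernstein's method.

\begin{lemma}\label{lem:lip}
We have $|\nabla u|\le C$ in $\Omega$.
\end{lemma}

\begin{proof}
Where $q>0$, the functions $(\phi,\psi)$ are local coordinates. Let $b=\int_q^1\rho\,dq/q$, and regard $K=(1-M^2)/\rho^2$ as a function of $b$. It is analytic near $0$, with $K(0)=0$ and $K'(0)=\gamma+1$. The flow angle $\vartheta$ satisfies $\vartheta_\phi=-b_\psi$ and $\vartheta_\psi=Kb_\phi$, whence
\begin{equation}\label{eq:b}
b_{\psi\psi}+(Kb_\phi)_\phi=0,\qquad b_\psi=\pm1/(rq)\ \text{ on }\Gamma .
\end{equation}
Choose first $\Lambda$ large and then $\delta_0<1/2$ small, so that
\begin{equation}\label{eq:Kchoice}
KK''\le K'^2,\qquad 2\Lambda K'-K''-2\Lambda^2K\ge1\qquad\text{for }w\le\delta_0 .
\end{equation}
By Lemma \ref{lem:away}, it suffices to bound $P=b_\psi$ and $Z=b_\phi$ in $U=\{w<\delta_0\}$. Both are uniformly bounded on $\{w=\delta_0\}$, and both tend to zero at infinity if $U$ is unbounded.

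Differentiate \eqref{eq:b} in $\psi$ and substitute $KZ_\phi=-P_\psi-K'Z^2$. This gives
\[
P_{\psi\psi}+KP_{\phi\phi}+2K'ZP_\phi-\frac{K'}KPP_\psi+\Big(K''-\frac{K'^2}K\Big)Z^2P=0 .
\]
Since $P$ is bounded on $\Gamma$, the maximum principle and \eqref{eq:Kchoice} yield $|P|\le C$ in $U$.

Next let $\mathcal M=\partial_\psi^2+K\partial_\phi^2+3K'Z\partial_\phi$. From \eqref{eq:b},
\[
\mathcal MZ=-K''Z^3,\qquad \mathcal Mb=2K'Z^2,\qquad |Z_\psi|=|P_\phi|\le C(1+|Z|)\ \text{ on }\Gamma .
\]
Put $\beta=\Lambda'\tanh y$, and consider a maximum point of $H=\log|Z|+\Lambda b+\beta$ in $\overline U$. We may assume that $w<\delta_0$ and $|Z|\ge1$ there. If $\Lambda'$ is large, the point is not on $\Gamma$, where we would have $\partial_yH>0$. At an interior maximum, $\nabla\log|Z|=-\Lambda\nabla b-\nabla\beta$. Since $|\mathcal M\beta|\le C(1+|Z|)$, we get
\[
0\ge\mathcal MH\ge(2\Lambda K'-K'')Z^2-2\Lambda^2(KZ^2+P^2)-C(1+|Z|).
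\]
By \eqref{eq:Kchoice}, $|Z|\le C$ at this point, and hence throughout $U$.
\end{proof}

\subsection{A subelliptic estimate}

\begin{lemma}\label{lem:hopf}
We have $w\ge c\min(y,1)$ in $\Omega$. In particular, $\sigma^2\le1-c$.
\end{lemma}

\begin{proof}
Consider a point $x$ at a small distance $y$ from $\Gamma$, with $w(x)\le y$. By Lemma \ref{lem:lip}, $(\phi,\psi)$ is a uniformly bi-Lipschitz chart on a neighborhood of $x$ in $\overline\Omega$ of uniform size. Change the sign of $\psi$ if necessary, so that $\psi\ge0$ there. Then $b_\psi=1/(rq)\ge c_0>0$ on $\psi=0$.

Let $(\phi_1,\psi_1)$ be the coordinates of $x$, and let $\bar b(\psi)$ be the mean of $b(\cdot,\psi)$ over $[\phi_1,\phi_1+\eta\psi_1]$, where $0<\eta<1$. For these $\phi$ and $0\le\psi\le\psi_1$ we have $|Kb_\phi|\le C\psi_1$. Thus \eqref{eq:b} gives $|\bar b''|\le C/\eta$, and
\[
b(x)\ge\bar b(\psi_1)-C\eta\psi_1\ge(c_0-C\psi_1/\eta-C\eta)\psi_1 .
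\]
Fixing $\eta$ small and then $y_0$ small, we find $w\ge cy$ for $y\le y_0$.

In $\{y>y_0\}$, the function $v=(cy_0-w)_+$ is a bounded subsolution of $\dv(a\nabla\,\cdot\,)$ that vanishes on $y=y_0$. Hence $\int\zeta^2a\nabla v\cdot\nabla v\le C\int|\nabla\zeta|^2$ for every cutoff $\zeta$ of bounded support. Logarithmic cutoffs at infinity show that $v=0$.
\end{proof}

\begin{proposition}\label{prop:sub}
In $\Omega$ we have
\begin{equation}\label{eq:form}
a\xi\cdot\xi\simeq(\xi\cdot\nu)^2+w\,(\xi\cdot\tau)^2,\qquad |A_{12}|\le C\min(y,1).
\end{equation}
Moreover, every smooth function $v$ satisfies
\begin{equation}\label{eq:sub}
\|\jD^{-1/3}\bn v\|^2\le C\int_\cC A\bn v\cdot\bn v .
\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:lip} gives $|u\cdot\nu|\le C\min(y,1)$, and hence the bound on $A_{12}$. Together with Lemma \ref{lem:hopf}, it also gives $a\nu\cdot\nu\ge c$ and $A_{12}^2\le Cw$. Since $\det a\simeq w$, completing the square proves \eqref{eq:form}. Estimate \eqref{eq:sub} follows by applying to each Fourier coefficient of $v$ the inequality
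\begin{equation}\label{eq:airyineq}
|k|^{4/3}\int_0^1|f|^2dy\le C\int_0^1\big(|f'|^2+k^2y|f|^2\big)dy,\qquad |k|\ge1 .
\end{equation}
To prove it, use the last term on $y>|k|^{-2/3}/2$, and then Poincar\'e's inequality on $(0,|k|^{-2/3})$.
\end{proof}

Since $A_{22}\ge c$, equation \eqref{eq:F} and the identity $\partial_yp_1=\partial p_2$ can be written in $\cC$ as
\begin{equation}\label{eq:CK}
\partial_yp=G_1(\theta,y,p)\,\partial p+G_0(\theta,y,p).
\end{equation}
At the values taken by the flow, the derivatives of order $l$ of $F$, $G_0$ and $G_1$ are bounded by $C^{l+1}l!$. By Lemma \ref{lem:hopf}, $u$ satisfies uniform analytic estimates in $\{y\ge1/2\}$.

\section{Gevrey regularity up to the critical speed}\label{sec:gevrey}

We first estimate a subsonic flow, treating the inductive step and the base case separately. We then let the speed of the stream increase to its critical value.

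\subsection{Uniform estimates for subsonic flows}

\subsubsection{Induction hypotheses}

For $k\ge1$ let
\[
N_k=\|\partial^kp\|,\qquad S_k=\|\partial^kp\|_\infty,\qquad E_k^2=\int_\cC A\,\partial^kp\cdot\partial^kp .
\]
By \eqref{eq:sub} and interpolation,
\begin{equation}\label{eq:interp}
\||D|^{k-1/3}p\|\le CE_k,\qquad N_k^3\le CE_{k+1}E_k^2 .
\end{equation}
Differentiating \eqref{eq:F} $k$ times and testing with $\partial^k\phi$ leaves only a term on $y=1$, where the flow is uniformly analytic. Therefore
\begin{equation}\label{eq:test}
\Big|\int_\cC\partial^kF\cdot\partial^kp\Big|\le(C^kk!)^2 .
\end{equation}
Here and below, $\partial$ acts on $F$ and $A$ as a total derivative. We shall also use
\begin{equation}\label{eq:sob}
\|f\|_\infty\le C\big(\|f\|+\|\partial f\|+\|\partial_yf\|+\|\partial\partial_yf\|\big).
\end{equation}

Given $C_0,B\ge1$, the induction hypothesis $H(k)$ is
\begin{align*}
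N_j&\le C_0B^{(j-10)_+}(j-2)!^{\,3/2} &&\text{for }2\le j\le k,\\
S_j&\le C_0B^{(j-7)_+}j!^{\,3/2} &&\text{for }1\le j\le k-2 .
\end{align*}
We abbreviate $\bN_j=B^{j-10}(j-2)!^{\,3/2}$. During the induction, constants may depend on $C_0$, but not on $B$ or $k$.

\subsubsection{Estimate of the nonlinear term}

With $f=(\theta,p)$, and with $y$ as a parameter, Fa\`a di Bruno's formula reads
\begin{equation}\label{eq:faa}
\partial^nF=n!\sum_{l=1}^n\ \sum_{\substack{j_1+\dots+j_l=n\\ j_\mu\ge1}}\frac{F^{(l)}(f)}{l!}\Big(\frac{\partial^{j_1}f}{j_1!},\dots,\frac{\partial^{j_l}f}{j_l!}\Big).
\end{equation}
For $n\ge3$ we split it as
\begin{equation}\label{eq:split}
\partial^nF=A\,\partial^np+n(\partial A)\,\partial^{n-1}p+T_n ,
\end{equation}
where $T_n$ collects the terms with $\max j_\mu\le n-2$.

\begin{lemma}\label{lem:comb}
For fixed $i\ge1$ and $C_1>0$, there is $C$ such that, for all $n>i$,
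\[
\sum_{l\ge2}C_1^l\sum_{\substack{j_1+\dots+j_l=n\\1\le j_\mu\le n-i}}(j_1!\cdots j_l!)^{1/2}\le C\,(n-i)!^{\,1/2}.
\]
\end{lemma}

\begin{proof}
We have $\sum_{j=1}^N(j!\,(N+1-j)!)^{1/2}\le C_*N!^{\,1/2}$, because all terms are at most $N!^{\,1/2}$ and all but four are $O(N!^{\,1/2}/N)$. By induction on $l$, the inner sum in the statement is at most $C_*^l(n-l+1)!^{\,1/2}$, even without the upper restriction on $j_\mu$. For $l>i$ we have $(n-l+1)!\le(n-i)!/(l-1-i)!$, so these values of $l$ contribute at most $C(n-i)!^{\,1/2}$.

For $l\le i$, single out the largest index $j\in[n/i,n-i]$. The contribution is at most $C\sum_j(j!\,(n-j)!)^{1/2}$. Each term is $O((n-i)!^{\,1/2})$. For large $n$, all terms but two are $O((n-i)!^{\,1/2}/n)$.
\end{proof}

\begin{lemma}\label{lem:T}
Let $k\ge21$ and assume $H(k-1)$. For $k-1\le n\le k+2$,
\[
\|T_n\|\le Cn^2\big(N_{n-2}+B^{-1}\bN_{n-2}\big).
\]
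\end{lemma}

\begin{proof}
Consider first the terms of \eqref{eq:faa} whose largest index is $n-i$, with $2\le i\le7$. Their number is bounded, and their other factors are bounded in $L^\infty$ independently of $B$. They contribute at most $Cn^iN_{n-i}$. For $i\ge3$ this is at most
\[
Cn^i(Bn^{3/2})^{2-i}\bN_{n-2}\le Cn^2B^{-1}\bN_{n-2}.
\]
In the remaining terms all indices are at most $n-8$, and $\sum_\mu(j_\mu-7)_+\le n-14$. We estimate every factor in $L^\infty$. By Lemma \ref{lem:comb}, these terms contribute at most
\[
CB^{n-14}\,n!\,(n-8)!^{\,1/2}\le Cn^2B^{-2}\bN_{n-2}. \qedhere
\]
\end{proof}

\subsubsection{Inductive step}

\begin{lemma}\label{lem:step}
Given $C_0$, there is $B$ such that $H(k-1)$ implies $H(k)$ for all $k\ge21$.
\end{lemma}

\begin{proof}
Integrate by parts in $\theta$, insert \eqref{eq:split}, and use the symmetry of $A$:
\[
\int_\cC\partial^nF\cdot\partial^np=-\int_\cC\partial^{n+1}F\cdot\partial^{n-1}p
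=E_n^2+\frac n2\int_\cC(\partial^2A)\,\partial^{n-1}p\cdot\partial^{n-1}p-\int_\cC T_{n+1}\cdot\partial^{n-1}p .
\]
By \eqref{eq:test}, it follows that
\[
E_n^2\le\big(CnN_{n-1}+\|T_{n+1}\|\big)N_{n-1}+(C^nn!)^2 .
\]
For $n=k,k+1$ and $B$ large, the last term is at most $\bN_{k-1}^2$. Lemma \ref{lem:T} then gives
\[
E_k\le Ck\bN_{k-1}\le CB^{-1}k^{-1/2}\bN_k,\qquad E_{k+1}\le Ck\,(N_k+\bN_k).
\]
The powers of $k$ cancel in \eqref{eq:interp}, and we obtain $N_k^3\le CB^{-2}(N_k+\bN_k)\bN_k^2$. For large $B$ this forces $N_k\le\bN_k$.

It remains to bound $S_j$ for $j=k-2$. By \eqref{eq:split} and Lemma \ref{lem:T}, $\|\partial^kF\|\le C\bN_k$. Derivatives in $\theta$ of lower positive order obey the same bound, by Poincar\'e's inequality on $\T$. Since $\partial_yp_1=\partial p_2$ and $\partial_yF_2=-\partial F_1$, \eqref{eq:sob} yields
\[
\|\partial^jp_1\|_\infty+\|\partial^jF_2\|_\infty\le C\bN_k=CB^{j-8}j!^{\,3/2}.
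\]
The difference $\partial^jF_2-A_{21}\partial^jp_1-A_{22}\partial^jp_2$ consists of terms of \eqref{eq:faa} with all indices at most $j-1$. For these, $\sum_\mu(j_\mu-7)_+\le j-8$, so Lemma \ref{lem:comb} with $i=1$ gives the same bound. Since $A_{22}\ge c$, we conclude that $S_j\le CB^{j-8}j!^{\,3/2}\le B^{j-7}j!^{\,3/2}$ for large $B$.
\end{proof}

\subsubsection{Base regularity estimate}

\begin{lemma}\label{lem:base}
For every $k$ there is a uniform $C_k$ with $N_k+S_k\le C_k$.
\end{lemma}

\begin{proof}
We use two standard consequences of the paraproduct decomposition on $\T$; see \cite[Chapter 2]{BCD}. For $t>0$,
\[
\|\partial^if\,\partial^jg\|_{H^t}\le C\big(\|f\|_{L^\infty}\|g\|_{H^{i+j+t}}+\|g\|_{L^\infty}\|f\|_{H^{i+j+t}}\big),
\]
and $\|G(\cdot,f)\|_{H^t}\le C(1+\|f\|_{H^t})$ for smooth $G$ and bounded $f$.

Write $\partial F=A\,\partial p+F_\theta$, where $F_\theta$ is the partial derivative. By Lemma \ref{lem:lip}, $\partial p$ and $\partial A$ are bounded. Leibniz's rule and the two estimates give, for each $y$,
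\[
\|\partial^kF-A\,\partial^kp\|_{H^{1/3}(\T)}\le C_k\big(1+\|p\|_{H^{k-2/3}(\T)}\big).
\]
From \eqref{eq:interp} and \eqref{eq:test} we deduce
\[
\||D|^{k-1/3}p\|^2\le C_k\big(1+\||D|^{k-2/3}p\|\big)\||D|^{k-1/3}p\|+C_k .
\]
Interpolation with $\|p\|\le C$ bounds the left side. Hence all $N_k$ are bounded. By \eqref{eq:CK} the same is true of $\|\partial^k\partial_yp\|$, and \eqref{eq:sob} bounds $S_k$.
\end{proof}

\subsubsection{Gevrey regularity}

\begin{proposition}\label{prop:gevrey}
Every subsonic flow satisfies the bound in \eqref{eq:gevrey} with a uniform constant.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:base}, $H(20)$ holds for some uniform $C_0$ and every $B\ge1$. Lemma \ref{lem:step} then gives $S_j\le C^jj!^{\,3/2}$ for all $j\ge1$.

By \eqref{eq:CK}, each component of $\partial^k\partial_y^lp$ at a given point is a universal polynomial, with nonnegative coefficients, in the derivatives of $G_0,G_1$ and in the $\partial^jp$, $j\ge1$. In each monomial the orders $j_\mu$ add up to at most $k+l$, so that $\prod j_\mu!^{\,1/2}\le(k+l)!^{\,1/2}$. If each $\partial^jp$ is replaced by $C^jj!$, the Cauchy--Kovalevskaya majorant bounds the polynomial by $C^{k+l+1}(k+l)!$. Therefore
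\[
|\partial^k\partial_y^lp|\le C^{k+l+1}(k+l)!^{\,3/2}\qquad\text{in }\cC .
\]
The change of variables \eqref{eq:coord} is analytic, and $u$ is uniformly analytic for $y\ge1/2$. The assertion follows.
\end{proof}

\subsection{The subsonic branch and its endpoint}

Put $\tilde\phi=\phi-\sigma x_1$ and $G^0=-(m(\sigma e_1)\cdot e_1)\nabla^\perp(\eta(y)x_2)$, where $\eta$ is a cutoff equal to $1$ near $y=0$. The field $m(\sigma e_1)-G^0$ is divergence free and vanishes near $\Gamma$. Hence \eqref{eq:flow} is equivalent to
\begin{equation}\label{eq:weak}
\int_\Omega\big(m(\sigma e_1+\nabla\tilde\phi)-m(\sigma e_1)+G^0\big)\cdot\nabla\zeta=0 .
\end{equation}
By density, every $\zeta$ with $\nabla\zeta\in L^2(\Omega)$ is a test function. The strict monotonicity of $m$ shows that there is at most one flow for given $(h,\sigma)$. For a subsonic flow, testing with $\tilde\phi$ and using $\sigma^2\le1-c$ bounds $\nabla\tilde\phi$ in $L^2(\Omega)$. Interior estimates and Proposition \ref{prop:gevrey} then give
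\begin{equation}\label{eq:Hk}
\|u-\sigma e_1\|_{H^k(\Omega)}\le C_k .
\end{equation}

We identify the domains of different profiles through \eqref{eq:coord}. A flow is \emph{admissible} if it is a locally smooth limit of subsonic flows whose profiles obey fixed bounds on $\|h\|_X$ and $1/r$. This includes the subsonic flows. All the preceding estimates pass to admissible flows.

\begin{lemma}\label{lem:lin}
Let $u$ be admissible.
\begin{enumerate}
\item[(a)] For $G\in H^\infty(\Omega)^2$ there is $v$, unique up to a constant, with $\nabla v\in H^\infty(\Omega)$ and $\int_\Omega(a\nabla v-G)\cdot\nabla\zeta=0$ for all $\zeta$. It satisfies $\|\nabla v\|_{H^k}\le C_k\|G\|_{H^{k+2}}$.
\item[(b)] For $f\in C^\infty(\T)$ there is a unique $v$ with $\nabla v\in H^\infty(\Omega)$, $\dv(a\nabla v)=0$ and $v|_\Gamma=f$. It satisfies $\sup_\Gamma|(A\bn v)_2|\le C\|f\|_{H^{5/2}(\T)}$.
\end{enumerate}
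\end{lemma}

\begin{proof}
Uniqueness follows by testing. For existence, replace $a$ by $a+\eps I$. It suffices to prove bounds independent of $\eps$. Let $e_k^2=\int_\cC A\bn\partial^kv\cdot\bn\partial^kv$.

(a) Testing with $v$ and using \eqref{eq:sub} gives $\int_\Omega a\nabla v\cdot\nabla v\le C\|G\|_{H^1}^2$. Interior estimates then control $\nabla v$ for $y\ge1/2$. Now differentiate $k$ times in $\theta$ and test with $\partial^kv$ on $\cC$. The commutator $[\partial^k,A]$ has order $k-1$, so
\[
\|\jD^{k-1/3}\bn v\|\le C_k(e_k+e_0)\le C_k\big(\|\jD^{k-2/3}\bn v\|+\|G\|_{H^{k+1}}\big).
\]
The first term on the right is absorbed by interpolation with the case $k=0$. Normal derivatives are recovered from the equation, since $A_{22}\ge c$.

(b) Extend $f$ to a function $\tilde f$ that vanishes for $y\ge1/2$, with $\|\tilde f\|_{H^{k+1}}\le C_k\|f\|_{H^{k+1/2}}$. Repeat the argument with the test functions $\partial^k(v-\tilde f)$, using $|A\xi|^2\le CA\xi\cdot\xi$. This gives $e_k\le C_k\|f\|_{H^{k+1/2}}$. In particular, $Y=A\bn v$ satisfies $\|Y\|+\|\partial^2Y\|\le C\|f\|_{H^{5/2}}$. Since $\partial_yY_2=-\partial Y_1$, both $Y_2$ and $\partial Y_2$ are controlled in $H^1(\cC)$. The trace of $Y_2$ is thus controlled in $H^{3/2}(\T)\subset L^\infty(\T)$.
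\end{proof}

\begin{proposition}\label{prop:param}
The pairs $(h,\sigma)$ that carry a subsonic flow form an open subset of $\cP\times\mathbb R$. On this set, $(h,\sigma)\mapsto\nabla\tilde\phi\in H^k$ is analytic for every $k$, and each of its derivatives has a uniform bound.
\end{proposition}

\begin{proof}
In the coordinates \eqref{eq:coord}, the flux in \eqref{eq:weak} is an analytic $H^k$-valued function of $h$, $\sigma$ and $\nabla\tilde\phi\in H^k$, for $k\ge2$. At a subsonic flow, the linearized problem is uniquely solvable without loss of derivatives, by the Lax--Milgram theorem and elliptic regularity. The implicit function theorem gives openness and analyticity.

A derivative of $\tilde\phi$ of order $j$ in $(h,\sigma)$ solves the problem of Lemma \ref{lem:lin}(a). Apart from a smooth term of bounded support, its source is a finite sum of products. Each product contains $\nabla\tilde\phi$ or one of its derivatives of order less than $j$ in $(h,\sigma)$. The other factors are of the same kind, or are smooth with bounded derivatives. The bounds follow from \eqref{eq:Hk} by induction on $j$, for all $k$ at once.
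\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
The flow for $\sigma=0$ is $u=0$. Let $[0,\sigma_c)$ be the maximal interval on which a subsonic flow exists. Lemma \ref{lem:hopf} gives $\sigma_c<1$. By Proposition \ref{prop:param}, the branch extends to a $C^\infty$ map on $[0,\sigma_c]$, whose endpoint is an admissible flow. By maximality this flow is not subsonic. By Lemma \ref{lem:hopf}, it therefore has sonic points, and they lie on $\Gamma$. Proposition \ref{prop:gevrey} gives \eqref{eq:gevrey}.
\end{proof}

\section{Optimality for generic profiles}\label{sec:sharp}

From now on $h\in\Pev$ and $\sigma>0$. By uniqueness, $\phi$ is even in $x_2$ and $\psi$ is odd. We shall show that better regularity on an open set of profiles would pass to the linearized problem, and that the linearized problem does not have it.

\subsection{Variation of the speed and of the profile}

For an admissible flow, $\partial_\sigma\phi$ denotes the solution $v$ of
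\[
\dv(a\nabla v)=0,\qquad a\nabla v\cdot\nu=0\ \text{ on }\Gamma,\qquad \nabla v-e_1\in H^\infty(\Omega).
\]
By Lemma \ref{lem:lin} and Proposition \ref{prop:param}, it is the limit of the actual derivatives along any approximating sequence of subsonic flows. We write $q_\sigma$ for the corresponding variation of the wall speed. The next lemma carries the classical comparison argument \cite{Gilbarg} to sonic points.

\begin{lemma}\label{lem:mono}
For an admissible flow, $F_1(\cdot,0)$ is negative on $(0,\pi)$ and has simple zeros at $0$ and $\pi$. At every sonic point, $q_\sigma>0$.
\end{lemma}

\begin{proof}
Let $v=\partial_\sigma\phi$, and define the odd function $\chi$ by $\nabla\chi=(a\nabla v)^\perp$. Both $\psi$ and $\chi$ vanish on the boundary of $\Omega^+=\Omega\cap\{x_2>0\}$, and their gradients tend to positive multiples of $e_2$ at infinity. With $\delta=\det A\simeq w$, they solve
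\[
\dv(\rho^{-1}\nabla\psi)=0,\qquad \bn\cdot(\delta^{-1}A\bn\chi)=0 .
\]
Both equations are elliptic in $\Omega$, so $\psi,\chi>0$ in $\Omega^+$. The first is uniformly elliptic, and Hopf's lemma gives $F_1=-\psi_y<0$ on the upper arc. Near the wall points $\theta=0,\pi$, the function $\psi$ is analytic. Its leading Taylor term is harmonic, has one sign in a quadrant and vanishes on the sides of that quadrant. It therefore has degree two, and the zeros of $F_1$ are simple.

Let $\theta_0\in(0,\pi)$ be sonic, and let $I\subset(0,\pi)$ be a compact interval around it. Choose a smooth $\eta(\theta)$ equal to $1$ at $\theta_0$ and to $-1$ at the ends of $I$. On $I\times[0,1/\Lambda]$ define
\[
\beta(\theta,y)=\int_0^y\frac{\delta}{A_{22}}(\theta,y')\,\big(\eta(\theta)+\Lambda y'\big)\,dy' .
\]
Then $\partial_y(\delta^{-1}A_{22}\beta_y)=\Lambda$. The other three terms of $\bn\cdot(\delta^{-1}A\bn\beta)$ are bounded independently of $\Lambda$. This follows from
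\[
\delta\ge cy,\qquad A_{12},\ \beta_\theta,\ \beta_{\theta\theta}=O(y),\qquad \beta_{\theta y}=O(1),\qquad \frac{A_{11}}\delta=\frac1{A_{22}}\Big(1+\frac{A_{12}^2}\delta\Big).
\]
Thus $\beta$ is a subsolution for large $\Lambda$. It is nonpositive on the bottom and on the lateral sides of the rectangle, while $\chi>0$ on the top. Hence $\chi\ge\eps\beta$ for some $\eps>0$. On the other hand,
\[
\chi_y=-(\delta v_\theta+A_{12}\chi_\theta)/A_{22}=-\delta v_\theta/A_{22}+O(y^2).
\]
So $\chi/\beta\to-v_\theta(\theta_0,0)$ as $y\to0$ along $\theta=\theta_0$, and $q_\sigma=-v_\theta/r>0$ there.
\end{proof}

\begin{lemma}\label{lem:lipc}
The function $\sigma_c$ is locally Lipschitz on $\Pev$, and $p\in C^\infty(\overline\cC)$ at the critical speed depends continuously on $h$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:mono} and compactness, there is a uniform $c$ such that $q_\sigma\ge c$ at all wall points where $q\ge1-c$. Start from a subsonic flow and follow either of the paths
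\[
t\mapsto(h,\sigma-t),\qquad t\mapsto(h+tg,\ \sigma-Lt\|g\|_X),
\]
with $g$ small and $L$ large. By Proposition \ref{prop:param}, $\max_\Gamma q$ cannot increase while it exceeds $1-c$. The flow can therefore be continued, and stays subsonic, as long as the speed of the stream is positive.

The first path shows that the positive speeds carrying a subsonic flow are exactly those in $(0,\sigma_c)$. The second then gives $\sigma_c(h+g)\ge\sigma_c(h)-L\|g\|_X$, and the roles of the two profiles can be exchanged. Continuity of the critical flow follows from compactness and uniqueness.
\end{proof}

Consider a finite-dimensional family $h+\sum t_ig_i$ in $\Pev$. All derivatives of $p(\theta,y;t,\sigma)$ are bounded on $\{\sigma<\sigma_c\}$, which is locally a Lipschitz domain. By Stein's theorem \cite[Chapter VI]{Stein}, $p$ extends smoothly across $\sigma=\sigma_c$. The extension need not be a flow. We use it only to apply Taylor's formula and Sard's theorem.

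Let a dot denote the derivative along $h+tg$ at fixed $(\theta,y,\sigma)$. The point \eqref{eq:coord} moves with velocity $g\nu+g'\tau$. The variation of $\phi$ at a fixed point of the plane is therefore
\begin{equation}\label{eq:euler}
v=\dot\phi-gp_2-g'p_1/J .
\end{equation}
It solves $\dv(a\nabla v)=0$, with $\nabla v\in H^\infty(\Omega)$. Differentiating the condition $\psi|_\Gamma=0$ gives $(A\bn v)_2=\partial(gF_1)$ on $\Gamma$, that is,
\begin{equation}\label{eq:Tg}
\int_\Omega a\nabla v\cdot\nabla\zeta=\int_\T gF_1\,\partial\zeta\,\big|_{y=0}\,d\theta\qquad\text{for all }\zeta .
\end{equation}
On the upper arc of $\Gamma$,
\begin{equation}\label{eq:qdot}
r\dot q=-v_\theta-gq+g'q_\theta .
\end{equation}
These identities persist at the critical speed. By Lemma \ref{lem:lin}(a), \eqref{eq:Tg} and \eqref{eq:qdot} define $v=\cT g$ and $\dot q$ for every smooth even $g$, continuously in the $C^\infty$ topology.

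Let $\Sigma\subset\T$ be the sonic set of the critical flow. We call $h$ \emph{nondegenerate} if $q_{\theta\theta}<0$ on $\Sigma$. In that case $\Sigma$ is finite.

\begin{lemma}\label{lem:dense}
Nondegenerate profiles are dense in $\Pev$.
\end{lemma}

\begin{proof}
Fix $h$ and $\theta_0\in\Sigma\cap(0,\pi)$. Let $v$ be the solution of Lemma \ref{lem:lin}(b) with even datum $f$. The flux $(A\bn v)_2|_\Gamma$ is even. It has mean zero, as one sees by testing with $\zeta=1$. By Lemma \ref{lem:mono}, its odd primitive equals $gF_1$ for a smooth even $g$. Hence $v=\cT g$, and $|g(\theta_0)|+|g'(\theta_0)|\le C\|f\|_{H^{5/2}}$. Since $q_\theta(\theta_0)=0$, \eqref{eq:qdot} gives
\[
q_\sigma\dot q_\theta-q_{\sigma\theta}\dot q=-q_\sigma f''/r+O(\|f\|_{H^{5/2}})\qquad\text{at }\theta_0 .
\]
The functional $f\mapsto f''(\theta_0)$ is unbounded in the $H^{5/2}$ norm. So the left side is nonzero for some $g$, which by continuity can be taken to be a trigonometric polynomial.

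As $\Sigma$ is compact, finitely many such $g_i$ make $(\theta,t,\sigma)\mapsto(q,q_\theta)$ a submersion near $\Sigma\times\{(0,\sigma_c)\}$. By Sard's theorem, for almost every small $t$ the point $(1,0)$ is a regular value of $(\theta,\sigma)\mapsto(q,q_\theta)$ in this neighborhood. At its preimages the Jacobian is $-q_\sigma q_{\theta\theta}$. By Lemma \ref{lem:lipc}, the sonic points of $h+\sum t_ig_i$ are among these preimages.
\end{proof}

\subsection{The linearized problem with exponential weights}\label{sec:weights}

Throughout this subsection, $h$ is nondegenerate and \emph{we assume that its critical flow belongs to $G^s(\overline\Omega)$ for some $s\in[1,3/2)$}. Constants may depend on this flow and on the parameter $\eps$ introduced below.

We replace $y$ by $z=\log(1+y)$. Now $\bn=(\partial_\theta,\partial_z)$, the matrix $A$ is the coefficient matrix in these variables, and $\|\cdot\|$ is the norm of $L^2(\T\times(0,\infty))$. The new $A$ is bounded, and uniformly elliptic for $z\ge1$. Set
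\[
\bar z=\min(z,1),\qquad \fa(\theta)=A_{11}(\theta,0),\qquad \omega(\theta)=\prod_{\theta_i\in\Sigma\cap(0,\pi)}(\cos\theta-\cos\theta_i).
\]
Then $\fa\simeq\omega^2$, $|\fa'|\le C|\omega|$ and $w\simeq\bar z+\omega^2$. The functions $A_{22}$, $A_{12}/\bar z$, $\fa$ and $(A_{11}-\fa)/\bar z$ have Fourier coefficients $O(e^{-c|k|^{1/s}})$, uniformly in $z$. For large $z$ this follows from rescaled interior analytic estimates.

Let $\cE$ be the Hilbert space of complex functions, modulo constants, with norm
\[
\|v\|_\cE^2=\|v_z\|^2+\|\bar z^{1/2}v_\theta\|^2+\|\omega v_\theta\|^2 ,
\]
and let $Q(v,\zeta)=\int A\bn v\cdot\overline{\bn\zeta}$. By \eqref{eq:form}, \eqref{eq:airyineq} and the inequality $|f(0)|^2\le2\|f\|_{L^2}\|f'\|_{L^2}$,
\begin{equation}\label{eq:E}
Q(v,v)\simeq\|v\|_\cE^2,\qquad \|\jD^{-1/3}\bn v\|+\|v_\theta(\cdot,0)\|_{H^{-2/3}(\T)}\le C\|v\|_\cE .
\end{equation}
Since $\omega$ is a trigonometric polynomial, commuting it with a Fourier multiplier $\mu(D)$ and using \eqref{eq:E} gives
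\begin{equation}\label{eq:mult}
\|\mu(D)v\|_\cE\le C\sup_k\big(|\mu(k)|+\langle k\rangle^{1/3}|\mu(k+1)-\mu(k)|\big)\|v\|_\cE .
\end{equation}

\subsubsection{Conjugation}

For $\eps\in\mathbb R$ let $\Phi(k)=\eps\langle k\rangle^{2/3}$, $W_\eps=e^{\Phi(D)}$ and $Q_\eps(v,\zeta)=Q(W_{-\eps}v,W_\eps\zeta)$. This form is first defined on functions with finitely many Fourier modes, which are dense in $\cE$. Note that $Q_\eps(v,\zeta)=\overline{Q_{-\eps}(\zeta,v)}$.

\begin{lemma}\label{lem:conj}
The form $Q_\eps$ is bounded on $\cE$, and
\begin{equation}\label{eq:conj}
Q_\eps(v,\zeta)=Q(v,\zeta)-\int\big(i\fa'\Phi'(D)+\tfrac12\fa''\Phi'(D)^2\big)v_\theta\,\overline{\zeta_\theta}+O\big(\|\jD^{-1/3}v\|_\cE\|\zeta\|_\cE\big).
\end{equation}
If $|\lambda|\ge1$ and $\mu$ is real, supported in $|k|\le2|\lambda|$, with Lipschitz constant $L/|\lambda|$, then
\begin{equation}\label{eq:comm}
|Q_\eps(\mu(D)v,\zeta)-Q_\eps(v,\mu(D)\zeta)|\le CL|\lambda|^{-1/3}\|v\|_\cE\|\zeta\|_\cE .
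\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\hat b(n)=O(e^{-c|n|^{1/s}})$. The operator $W_\eps bW_{-\eps}$ sends the mode $k$ to the mode $k+n$ with coefficient $\hat b(n)e^{\Phi(k+n)-\Phi(k)}$. Taylor's formula gives
\[
e^{\Phi(k+n)-\Phi(k)}=1+n\Phi'(k)+\tfrac12n^2\Phi'(k)^2+O\big(\langle k\rangle^{-1}e^{C|n|^{2/3}}\big).
\]
Since $1/s>2/3$, Young's inequality shows that
\begin{equation}\label{eq:WbW}
W_\eps bW_{-\eps}=b-ib'\Phi'(D)-\tfrac12b''\Phi'(D)^2+R_b ,
\end{equation}
where $R_b:H^t(\T)\to H^{t+1}(\T)$ is bounded for every $t$.

For $b=\fa$, the remainder contributes at most $C\|\jD^{-2/3}v_\theta\|\,\|\jD^{-1/3}\zeta_\theta\|$. For $A_{22}$, $A_{12}/\bar z$ and $(A_{11}-\fa)/\bar z$, we only use that $W_\eps bW_{-\eps}-b$ has order $-1/3$. In these terms every tangential derivative comes with a factor $\bar z^{1/2}$. This proves \eqref{eq:conj}. Boundedness follows from $|\fa'|\le C|\omega|$ and \eqref{eq:E}.

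Finally, the matrix entries of $[W_\eps AW_{-\eps},\mu(D)]$ are bounded by $CL|\lambda|^{-1}\langle n\rangle^{-4}$. They vanish unless $|k|$ or $|k+n|$ is at most $2|\lambda|$. After multiplication by $\jD^{1/3}$ on both sides, this operator has norm at most $CL|\lambda|^{-1/3}$. With \eqref{eq:E}, this gives \eqref{eq:comm}.
\end{proof}

We next freeze the frequency. For large $|\lambda|$, let $\|v\|_\lambda^2=\|v_z\|^2+\lambda^2\|(\bar z+\omega^2)^{1/2}v\|^2$ and
\[
Q_\eps^\lambda(v,\zeta)=\int A\,(i\lambda v,v_z)\cdot\overline{(i\lambda\zeta,\zeta_z)}-\lambda^2\int\big(i\fa'\Phi'(\lambda)+\tfrac12\fa''\Phi'(\lambda)^2\big)v\bar\zeta .
\]
By \eqref{eq:airyineq}, $|\lambda|^{2/3}\|v\|\le C\|v\|_\lambda$. Consequently each term of $Q^\lambda_\eps$ is bounded by $C\|v\|_\lambda\|\zeta\|_\lambda$. Also, a multiplier $\mu(D)$ has norm at most $C(\sup|\mu|+|\lambda|^{1/3}\operatorname{Lip}\mu)$ with respect to $\|\cdot\|_\lambda$.

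For $0<\eta<1/8$ let $I_\lambda=\{|k-\lambda|\le\eta|\lambda|\}$. Let $\Pi$ be the piecewise linear multiplier that equals $1$ on $I_\lambda$ and vanishes for $|k-\lambda|\ge2\eta|\lambda|$. The norms $\|\cdot\|_\lambda$ and $\|\cdot\|_\cE$ are comparable on the range of $\Pi$. If $v$ has spectrum in $I_\lambda$, then
\begin{equation}\label{eq:freeze}
|Q_\eps(v,\Pi\zeta)-Q_\eps^\lambda(v,\zeta)|\le\big(C\eta+C_\eta|\lambda|^{-1/3}\big)\|v\|_\lambda\|\zeta\|_\lambda .
\end{equation}
Indeed, $k/\lambda$ and $\Phi'(k)/\Phi'(\lambda)$ are $1+O(\eta)$ on the support of $\Pi$. So \eqref{eq:conj} gives the estimate with $Q^\lambda_\eps(v,\Pi\zeta)$ in place of $Q^\lambda_\eps(v,\zeta)$. We then move $\Pi$ onto $v$. Its commutators with the coefficients are $O(1/(\eta|\lambda|))$ in $L^2$, and $\|(\lambda v,v_z)\|\le C|\lambda|^{1/3}\|v\|_\lambda$.

\subsubsection{The Airy model}

For $\theta_0\in\Sigma$, the numbers $d_0=A_{22}(\theta_0,0)$, $d_1=\partial_zA_{11}(\theta_0,0)$ and $\fa''(\theta_0)$ are positive. The operator
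\[
\mathcal A_{\theta_0}=-d_0\,\partial_\xi^2+d_1\xi\quad\text{on }(0,\infty),\qquad f'(0)=0,
\]
is self-adjoint, with positive discrete spectrum and rapidly decreasing eigenfunctions. We call $\eps$ \emph{resonant} if $\frac29\eps^2\fa''(\theta_0)$ is an eigenvalue of $\mathcal A_{\theta_0}$ for some $\theta_0\in\Sigma$. The resonant values form a nonempty discrete set that does not contain $0$.

\begin{lemma}\label{lem:nonres}
If $\eps>0$ is not resonant, there is $k_0$ such that all $v\in\cE$ satisfy
\[
\|v\|_\cE\le C\|Q_\eps(v,\cdot)\|_{\cE^*}+C\|\mathbf 1_{|D|\le k_0}v\|_\cE .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: frozen frequency.} We claim that, for large $|\lambda|$,
\begin{equation}\label{eq:infsup}
\|v\|_\lambda\le C\sup_\zeta|Q^\lambda_\eps(v,\zeta)|/\|\zeta\|_\lambda .
\end{equation}
Neither side involves derivatives in $\theta$. It is enough to prove the corresponding inequality for functions of $z$, uniformly in $\theta$. If it fails, there are $\theta_n$, $|\lambda_n|\to\infty$ and functions $f_n(z)$ of norm one for which the supremum tends to zero. Test with $f_n$ and take the real part. This gives $|\lambda_n|^{2/3}\|f_n\|_{L^2}\ge c$, so $|\lambda_n|^{1/3}\omega(\theta_n)$ is bounded. Along a subsequence, $\lambda_n$ has a fixed sign and
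\[
\theta_n\to\theta_0\in\Sigma,\qquad |\lambda_n|^{1/3}(\theta_n-\theta_0)\to\Theta\in\mathbb R .
\]
Write $f_n(z)=|\lambda_n|^{-1/3}\tilde f_n(|\lambda_n|^{2/3}z)$. The functions $\tilde f_n$ are bounded in $H^1$, and the integrals $\int\min(\xi,|\lambda_n|^{2/3})|\tilde f_n|^2d\xi$ are bounded. A subsequence thus converges in $L^2$ to some $f\ne0$ in the form domain of $\mathcal A_{\theta_0}$. Passing to the limit against test functions of bounded support, we find
\[
\mathcal A_{\theta_0}f=-\tfrac12\fa''(\theta_0)\big(\Theta\mp\tfrac23i\eps\big)^2f .
\]
An eigenvalue is real, so $\Theta=0$. Then $\eps$ is resonant, a contradiction.

\emph{Step 2: summation.} Fix $\eta$ small. By \eqref{eq:freeze} and \eqref{eq:infsup}, $\|v\|_\cE\le C\|Q_\eps(v,\cdot)\|_{\cE^*}$ whenever $v$ has spectrum in $I_\lambda$ and $|\lambda|$ is large.

Choose real multipliers with $\sum_j\mu_j^2=1$. Let $\mu_0$ have finite support. For $j\ge1$, let $\mu_j$ be supported in $I_{\lambda_j}$, with Lipschitz constant $C/|\lambda_j|$, where the $\lambda_j$ run through two geometric progressions of opposite signs. We have
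\[
\sum_j\|[\omega,\mu_j(D)]v_\theta\|^2\le C\|\jD^{-1/3}v_\theta\|^2 .
\]
By \eqref{eq:E}, the right side is controlled both by $\|v\|^2_\cE$ and by $\sum_j\|\mu_j(D)v\|_\cE^2$. These two quantities are therefore comparable. Finite overlap and \eqref{eq:mult} give $\|\sum_j\mu_j(D)\zeta_j\|^2_\cE\le C\sum_j\|\zeta_j\|_\cE^2$, and by duality
\[
\sum_j\|Q_\eps(v,\mu_j(D)\,\cdot\,)\|_{\cE^*}^2\le C\|Q_\eps(v,\cdot)\|^2_{\cE^*} .
\]
For large $|\lambda_j|$, \eqref{eq:comm} yields
\[
\|\mu_j(D)v\|_\cE\le C\|Q_\eps(v,\mu_j(D)\,\cdot\,)\|_{\cE^*}+C|\lambda_j|^{-1/3}\|v\|_\cE .
\]
Square this and sum over $|\lambda_j|\ge k_0/2$. The last terms are absorbed if $k_0$ is large.
\end{proof}

At a resonant value there are approximate null vectors. Let $f$ be a corresponding real eigenfunction of $\mathcal A_{\theta_0}$. Then $f(0)\ne0$, because $f'(0)=0$. Fix a nonzero $\varphi\in C_0^\infty(-1,1)$, and put, for large $\lambda>0$,
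\[
b_\lambda(\theta)=c_\lambda\sum_k\varphi\big(\lambda^{-2/3}(k-\lambda)\big)e^{ik(\theta-\theta_0)},\qquad
\zeta_\lambda=\lambda^{-1/3}b_\lambda(\theta)f(\lambda^{2/3}z),
\]
where $c_\lambda$ normalizes $b_\lambda$ in $L^2(\T)$.

\begin{lemma}\label{lem:quasi}
For this resonant $\eps$, we have $\|\zeta_\lambda\|_\cE\le C$ and $\|Q_\eps(\cdot,\zeta_\lambda)\|_{\cE^*}\to0$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
Let $d=\operatorname{dist}(\theta,\theta_0)+z$. Summation by parts and the decay of $f$ give
\[
\lambda^{2/3}\|d^j\zeta_\lambda\|+\|d^j\partial_z\zeta_\lambda\|\le C\lambda^{-2j/3},\qquad j=0,1,2 .
\]
In particular $\|\zeta_\lambda\|_\cE\le C$. The functions $A_{22}-d_0$, $A_{12}$, $\fa'$ and $\fa''-\fa''(\theta_0)$ are $O(d)$, and $A_{11}-d_1z=O(d^2)$. Up to an error $O(\lambda^{-1/3})\|v\|_\lambda$, the form $Q^\lambda_{-\eps}(\zeta_\lambda,v)$ therefore equals
\[
\int d_0\,\partial_z\zeta_\lambda\,\overline{v_z}+\big(d_1z\lambda^2-\tfrac29\eps^2\fa''(\theta_0)\lambda^{4/3}\big)\zeta_\lambda\bar v .
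\]
This integral vanishes by the choice of $f$. Now apply \eqref{eq:comm} with the multiplier $\Pi^2$, and then \eqref{eq:freeze} with the test function $\Pi v$. We obtain $\limsup\|Q_{-\eps}(\zeta_\lambda,\cdot)\|_{\cE^*}\le C\eta$, and $\eta$ is arbitrary.
\end{proof}

\subsubsection{Loss of regularity}

\begin{proposition}\label{prop:loss}
There are $\eps>0$ and a real even trigonometric polynomial $g$ such that $\dot q=0$ on $\Sigma$ and $W_\eps\cT g\notin\cE$.
\end{proposition}

\begin{proof}
Suppose not, and extend all operators complex linearly. The condition $\dot q|_\Sigma=0$ is expressed by finitely many independent functionals $\ell_i(g)$, which are continuous in some Sobolev norm. Choose even trigonometric polynomials $g_i$ with $\ell_i(g_j)=\delta_{ij}$, and set $\cR g=g-\sum\ell_i(g)g_i$. For every $\eps>0$,
\[
\|W_\eps\cR g\|_{H^{2/3}}\le C\|W_\eps g\|_{H^{2/3}} .
\]
Let $g$ be an even trigonometric polynomial and $v=\cT\cR g$. By assumption, $W_\eps v\in\cE$ for all $\eps$. Equation \eqref{eq:Tg} becomes
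\begin{equation}\label{eq:Tconj}
Q_\eps(W_\eps v,\zeta)=\int_\T(W_\eps F_1W_{-\eps})(W_\eps\cR g)\ \overline{\zeta_\theta}\,\Big|_{z=0}d\theta .
\end{equation}
By \eqref{eq:E} and \eqref{eq:WbW}, the right side is at most $C\|W_\eps\cR g\|_{H^{2/3}}\|\zeta\|_\cE$. The case $\eps=0$, $\zeta=v$ bounds $\|v\|_\cE$, and hence the low frequencies of $W_\eps v$. Lemma \ref{lem:nonres} now gives
\begin{equation}\label{eq:bound}
\|W_\eps\cT\cR g\|_\cE\le C\|W_\eps g\|_{H^{2/3}}
\end{equation}
for every nonresonant $\eps>0$.

Let $\eps>0$ be resonant, and choose nonresonant values $0<\eps_0<\eps<\eps_1$. The $\cE$-valued function
\[
\kappa\mapsto e^{\kappa^2}\,W_\kappa\cT\cR W_{-\kappa}g
\]
is entire. By \eqref{eq:mult}, $W_{it}$ has norm at most $C(1+|t|)$ on $\cE$ for real $t$. So this function is bounded in the strip $\eps_0\le\operatorname{Re}\kappa\le\eps_1$, and is at most $C\|g\|_{H^{2/3}}$ on its edges. By the three lines theorem, \eqref{eq:bound} also holds at the resonant value $\eps$.

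Define $g_\lambda$ by $W_\eps g_\lambda=\lambda^{-2/3}(b_\lambda(\theta)+b_\lambda(-\theta))$. The right side is bounded in $H^{2/3}$, and $\ell_i(g_\lambda)\to0$. Take $g=g_\lambda$ and $\zeta=\zeta_\lambda$ in \eqref{eq:Tconj}. The left side of \eqref{eq:Tconj} tends to zero, by \eqref{eq:bound} and Lemma \ref{lem:quasi}. On its right side,
\[
\partial\zeta_\lambda(\cdot,0)=i\lambda^{2/3}f(0)\big(b_\lambda+o(1)\big)\quad\text{in }L^2(\T).
\]
The measures $|b_\lambda|^2d\theta$ concentrate at $\theta_0$, and $b_\lambda(-\theta)$ has spectrum near $-\lambda$. By \eqref{eq:WbW}, the right side of \eqref{eq:Tconj} tends to $-iF_1(\theta_0,0)f(0)\ne0$. This is a contradiction.
\end{proof}

\subsection{Generic profiles and the Janzen--Rayleigh series}

\begin{proof}[Proof of Theorem \ref{th:B}]
(a) For rational $s\in[1,3/2)$ and $N\in\mathbb N$, let $\mathcal F_{s,N}$ be the set of $h\in\Pev$ whose critical flow satisfies
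\[
\sup_\cC|\partial^k\partial_y^lp|\le N^{k+l+1}(k+l)!^{\,s}\qquad\text{for all }k,l .
\]
These sets are closed, by Lemma \ref{lem:lipc}. By Baire's theorem, it suffices to show that they have empty interior. If one of them does not, Lemma \ref{lem:dense} provides a nondegenerate interior point $h$. Let $g$ be given by Proposition \ref{prop:loss}, and let $\Delta_t=\sigma_c(h+tg)-\sigma_c(h)$. We know that $\Delta_t=O(t)$.

We claim that $\Delta_t=O(t^2)$. The wall speed of the critical flow of $h+tg$ is
\[
q^t=q+t\dot q+\Delta_tq_\sigma+O(t^2).
\]
On $\Sigma$ we have $q^t\le1=q$, $\dot q=0$ and $q_\sigma>0$. Hence $\Delta_t\le Ct^2$. A sonic point of $q^t$ lies at a distance $d=o(1)$ from $\Sigma$. At this point $q_\sigma\ge c$, and nondegeneracy gives
\[
0\le-cd^2+C|t|d+\Delta_tq_\sigma+Ct^2 .
\]
Hence $\Delta_t\ge-Ct^2$, which proves the claim.

It follows that the critical flows satisfy $p^t=p+t\dot p+O(t^2)$ uniformly in $\cC$. For $0\le t\le t_0$ the profile $h+tg$ lies in $\mathcal F_{s,N}$. The Fourier coefficients of $\dot p$ therefore obey
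\[
|\widehat{\dot p}(k,y)|\le Ct^{-1}e^{-c|k|^{1/s}}+Ct,\qquad 0\le y\le1 .
\]
Choosing $t=t_0e^{-c|k|^{1/s}/2}$, we see that they are $O(e^{-c|k|^{1/s}/2})$. By \eqref{eq:euler}, a bound of the same type holds for $\bn v$, where $v=\cT g$. For $y\ge1$, interior analytic estimates on dyadic annuli give
\[
\|\partial^k\nabla v\|_{L^2(\{y\ge1\})}\le C^{k+1}k!\,\|\nabla v\|_{L^2(\Omega)} .
\]
Since $1/s>2/3$, we conclude that $W_\eps\cT g\in\cE$ for every $\eps$. This contradicts the choice of $g$.

(b) Let $h$ satisfy (a), and suppose that $p(\cdot,0)$ is analytic at the critical speed. By the Cauchy--Kovalevskaya theorem, \eqref{eq:CK} has an analytic solution $p^*$ with these data on $\T\times(-y_1,y_1)$, for some $y_1>0$. Near a stagnation point the flow is analytic up to the wall, so $p=p^*$ there. Both functions are analytic on the connected set $\T\times(0,y_1)$, and hence they coincide on it. The critical flow then belongs to $G^1(\overline\Omega)$, contrary to (a).

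(c) Suppose that $\sigma\mapsto p(\cdot,0)\in L^1(\T)$ continues holomorphically to a disc centered at $\sigma_c$. After shrinking the disc, the Fourier coefficients $\hat p(k;\sigma)$ are holomorphic and bounded there, uniformly in $k$. Fix a compact real segment in the disc, to the left of $\sigma_c$. On it the flows are uniformly subsonic, so $|\hat p(k;\sigma)|\le Ce^{-c|k|}$. The two constants theorem in the slit disc gives $|\hat p(k;\sigma_c)|\le Ce^{-c'|k|}$ for some $c'>0$. This contradicts (b).

Finally, $u_\sigma/\sigma$ is even and analytic near $\sigma=0$, and $M_\infty^2=\sigma^2/\cs(\sigma)^2$ is an increasing M\"obius function of $\sigma^2$. The Janzen--Rayleigh series is the Taylor series of $u_\sigma/\sigma$ in $M_\infty^2$. If it converged in $L^1(\Gamma)$ at a supercritical Mach number, its disc of convergence would contain the critical value. By analyticity, its sum would agree with $u_\sigma/\sigma$ for $0<\sigma<\sigma_c$. It would thus provide the continuation that we have just excluded.
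\end{proof}

\section{Conclusion}

For analytic profiles of positive curvature, $3/2$ is the smallest Gevrey order that holds for all critical potential flows. The upper bound and the obstruction both come from the Airy scaling at a sonic wall point, where a tangential frequency $k$ penetrates to the depth $|k|^{-2/3}$. For a generic symmetric profile, the subsonic branch reaches the critical Mach number with all its derivatives and cannot be continued analytically through it.

The category argument does not exhibit an individual profile, and it remains open whether the circle has the generic behavior. Nonconvex profiles, flows with circulation and three-dimensional bodies are not covered by the present proofs.

\begin{thebibliography}{99}\small
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{Bers54} L. Bers, Existence and uniqueness of a subsonic flow past a given profile, \emph{Comm. Pure Appl. Math.} 7 (1954).
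\bibitem{Bers58} L. Bers, \emph{Mathematical Aspects of Subsonic and Transonic Gas Dynamics}, Wiley, 1958.
\bibitem{CDSW} G.-Q. Chen, C. M. Dafermos, M. Slemrod and D. Wang, On two-dimensional sonic-subsonic flow, \emph{Comm. Math. Phys.} 271 (2007).
\bibitem{DFSS} A. Dall'Acqua, S. Fournais, T. \O stergaard S\o rensen and E. Stockmeyer, Real analyticity away from the nucleus of pseudorelativistic Hartree--Fock orbitals, \emph{Anal. PDE} 5 (2012).
\bibitem{FG} R. Finn and D. Gilbarg, Asymptotic behavior and uniqueness of plane subsonic flows, \emph{Comm. Pure Appl. Math.} 10 (1957).
\bibitem{Gilbarg} D. Gilbarg, Comparison methods in the theory of subsonic flows, \emph{J. Rational Mech. Anal.} 2 (1953).
\bibitem{GS} D. Gilbarg and M. Shiffman, On bodies achieving extreme values of the critical Mach number, I, \emph{J. Rational Mech. Anal.} 3 (1954).
\bibitem{GT} A. J. Guttmann and C. J. Thompson, Subsonic potential flow and the transonic controversy, \emph{SIAM J. Appl. Math.} 53 (1993).
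\bibitem{HWW} F. Huang, T. Wang and Y. Wang, On multi-dimensional sonic-subsonic flow, \emph{Acta Math. Sci. Ser. B} 31 (2011); arXiv:1103.0078.
\bibitem{Janzen} O. Janzen, Beitrag zu einer Theorie der station\"aren Str\"omung kompressibler Fl\"ussigkeiten, \emph{Phys. Z.} 14 (1913).
\bibitem{JPR} C. Josserand, Y. Pomeau and S. Rica, Vortex shedding in a model of superflow, \emph{Phys. D} 134 (1999); arXiv:physics/9901055.
\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and Quasilinear Elliptic Equations}, Academic Press, 1968.
\bibitem{MS} C. Marcati and Ch. Schwab, Analytic regularity for the incompressible Navier--Stokes equations in polygons, \emph{SIAM J. Math. Anal.} 52 (2020); arXiv:2004.11264.
\bibitem{Metivier} G. M\'etivier, Non-hypoellipticit\'e analytique pour $D_x^2+(x^2+y^2)D_y^2$, \emph{C. R. Acad. Sci. Paris S\'er. I} 292 (1981).
\bibitem{Morawetz} C. S. Morawetz, On the non-existence of continuous transonic flows past profiles I--III, \emph{Comm. Pure Appl. Math.} 9 (1956), 10 (1957), 11 (1958).
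\bibitem{Morrey} C. B. Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.
\bibitem{Rayleigh} Lord Rayleigh, On the flow of compressible fluid past an obstacle, \emph{Philos. Mag.} 32 (1916).
\bibitem{Shiffman} M. Shiffman, On the existence of subsonic flows of a compressible fluid, \emph{J. Rational Mech. Anal.} 1 (1952).
\bibitem{Stein} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\bibitem{VD} M. Van Dyke, Long series in mechanics: Janzen--Rayleigh expansion for a circle, \emph{Meccanica} 33 (1998).
\bibitem{VDG} M. D. Van Dyke and A. J. Guttmann, Subsonic potential flow past a circle and the transonic controversy, \emph{J. Austral. Math. Soc. Ser. B} 24 (1983).
\bibitem{WK} I. S. Wallerstein and U. Keshet, Compressible potential flows around round bodies: Janzen--Rayleigh expansion inferences, \emph{J. Fluid Mech.} 932 (2022); arXiv:2011.13381.
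\bibitem{WX16} C. Wang and Z. Xin, On sonic curves of smooth subsonic-sonic and transonic flows, \emph{SIAM J. Math. Anal.} 48 (2016).
\bibitem{WX21} C. Wang and Z. Xin, Regular subsonic-sonic flows in general nozzles, \emph{Adv. Math.} 380 (2021).
\bibitem{XX} C. Xie and Z. Xin, Global subsonic and subsonic-sonic flows through infinitely long nozzles, \emph{Indiana Univ. Math. J.} 56 (2007).
\end{thebibliography}

\end{document}
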